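\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cm}{\mathfrak c_m}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Bal}{\operatorname{Bal}}
\newcommand{\Weyl}{\operatorname{Weyl}}

\begin{document}
\title[Nodal domains for Yamabe-type equations]{Solutions to Yamabe-type equations with a prescribed number of nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed connected Riemannian manifold $(M,g)$ of dimension $m\ge7$ we study the Yamabe-type equation
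\[
\Delta_gu+bu=|u|^{2^*-2}u\quad\text{on }M,
\]
assuming neither symmetry nor coercivity. If $b<\frac{m-2}{4(m-1)}R_g$, we show that every sufficiently large integer is the exact number of nodal domains of some solution. The same holds for the Yamabe equation if $m\ge11$ and the Weyl tensor has no zeros, whatever the sign of the Yamabe invariant. In both cases, for any finite group of symmetries, there are infinitely many invariant nodal solutions.

We also show that the equation has infinitely many nodal solutions for generic $b\in\cC^\infty(M)$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m\ge3$ and let $2^*:=\frac{2m}{m-2}$. By a Yamabe-type equation we mean
\begin{equation}\label{abc}
-\dv_g(a\nabla u)+bu=c|u|^{2^*-2}u\quad\text{on }M,
\end{equation}
with $a,b,c\in\cC^\infty(M)$ and $a,c>0$. The model is the Yamabe equation
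\begin{equation}\tag{$\mathcal Y_g$}\label{Y}
\Delta_gu+\cm R_gu=|u|^{2^*-2}u,
\end{equation}
where $\Delta_g:=-\dv_g\nabla$, $\cm:=\frac{m-2}{4(m-1)}$ and $R_g$ is the scalar curvature. Its positive solutions correspond to conformal metrics of constant positive scalar curvature; see \cite{lp}. A solution is called \emph{nodal} if it changes sign, and its \emph{nodal domains} are the components of $\{u\ne0\}$. For the existence of one nodal solution to \eqref{Y} in high dimensions we refer to \cite{ah,cpt}.

Most results which give infinitely many nodal solutions rest on a large group of symmetries. On the round sphere they go back to Ding \cite{di}. Another family, made of one positive bubble and a ring of negative ones, was built by del Pino, Musso, Pacard and Pistoia \cite{dmpp}. Clapp and Fern\'andez \cite[Theorem 1.1]{cf} obtained infinitely many $\Gamma$-invariant nodal solutions to \eqref{abc} when the data are invariant under a group $\Gamma$ of isometries, all orbits have dimension between $1$ and $m-1$, and the linear part is coercive on invariant functions. For finite groups they obtained finitely many solutions, provided the orbits are large \cite[Theorem 1.3]{cf}. The number of nodal domains has been prescribed in situations where the problem reduces to an ordinary differential equation; see, e.g., \cite{fp}.

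Some restriction on $a$ and $c$ is unavoidable if finite orbits are allowed. Indeed, on the round sphere with $a=1$, $b=\cm R_g$ and $c=2+x_{m+1}$, the Kazdan--Warner identity \cite{kw} excludes every nontrivial solution. We shall assume that $a^{m/2}/c^{(m-2)/2}$ is constant. Passing to the metric $a^{2/(m-2)}g$ and rescaling $u$, equation \eqref{abc} then takes the form
\begin{equation}\label{P}
\Delta_gu+bu=|u|^{2^*-2}u\quad\text{on }M.
\end{equation}

Without symmetries, V\'etois \cite{v} found infinitely many solutions to \eqref{P} when $m\ge7$, $b<\cm R_g$ and $(M,g)$ is locally conformally flat. He used a compactness theorem in the spirit of Devillanova and Solimini \cite{ds}. Conformal flatness is essential to that approach, because the Weyl tensor enters the blow-up analysis of nodal solutions \cite{pv,pr}.

Our main result needs no conformal flatness, no coercivity and no symmetry, and it prescribes the number of nodal domains. We consider the assumptions
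\begin{itemize}
\item[$(H_1)$] $m\ge7$ and $\varpi:=\cm R_g-b$ is positive on $M$;
\item[$(H_2)$] $m\ge11$, $b=\cm R_g$, and $\varpi:=|\Weyl_g|_g$ is positive on $M$.
\end{itemize}
Let $S$ be the best constant for the embedding $D^{1,2}(\mathbb R^m)\hookrightarrow L^{2^*}(\mathbb R^m)$.

\begin{theorem}\label{main}
Assume $(H_1)$ or $(H_2)$. Let $\Gamma$ be a finite, possibly trivial, group of isometries which preserve $b$. Then, for every sufficiently large multiple $N$ of $\#\Gamma$, problem \eqref{P} has a $\Gamma$-invariant solution $u_N$ with exactly $N+1$ nodal domains. Moreover, in the sense of measures,
\[
\frac1N|u_N|^{2^*}dV_g\rightharpoonup S^{m/2}\frac{\varpi^{m/2}dV_g}{\int_M\varpi^{m/2}dV_g}\qquad\text{as }N\to\infty.
\]
\end{theorem}

Thus, under $(H_1)$ or $(H_2)$, the multiplicity statement in \cite[Theorem 1.1]{cf} holds for every finite group, even if it has fixed points. For the Yamabe equation we obtain the following consequence.

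\begin{corollary}\label{cor}
On every closed connected manifold of dimension $m\ge11$ there is an open and dense set of smooth metrics $g$ for which every sufficiently large integer is the number of nodal domains of a solution to \eqref{Y}.
\end{corollary}

For example, $(H_2)$ holds for compact complex hyperbolic manifolds of real dimension at least $12$, and for their $\cC^2$-small perturbations. These manifolds have finite isometry group and negative Yamabe invariant. Assumption $(H_1)$ holds on every manifold of dimension $m\ge7$ if $b$ is a constant smaller than $\cm\min R_g$.

Next, we drop the restriction on $b$.

\begin{theorem}\label{generic}
Let $m\ge7$. For every metric $g$ there is a dense $G_\delta$ subset of $\cC^\infty(M)$ such that, for every $b$ in this set, problem \eqref{P} has infinitely many nodal solutions.
\end{theorem}

One would like to know that \eqref{P} has infinitely many nodal solutions for every $b$ and every $m\ge3$. We do not prove this. Our results say nothing for $m\le6$, and they are only generic when $(H_1)$ and $(H_2)$ fail.

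The solution $u_N$ consists of a large positive background and $N$ negative bubbles spread over all of $M$. The bubbles behave like point charges in a neutralizing medium. We locate them by maximizing the energy over their positions, as Lin, Ni and Wei \cite{lnw} did for a subcritical problem. We separate them by a variant of an argument of Lieb for Coulomb gases; see \cite{ps}. The main difficulty is that the Morse index of the background tends to infinity. To overcome it we displace the bubbles by a vector field which depends on the background. This makes the energy convex in the background, and a maximum principle shows that the resulting max-min point is a true solution.

The second ingredient of Theorem \ref{generic} adapts an idea of Yang and Zhang \cite{yz} and Wang and Zhang \cite{wz}. They found infinitely many positive solutions to the critical Neumann problem by showing that certain families of configurations must contain one whose bubbles are aligned. We combine this idea with Struwe's monotonicity trick \cite{st}.

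In Section \ref{sec:main} we derive our results from two existence theorems. The first one is proved in Sections \ref{sec:one} to \ref{sec:max}, and the second one in Section \ref{sec:minimax}.

\section{Proof of the main results}\label{sec:main}

From now on $m\ge7$. We set
\[
p:=2^*-1\in(1,2),\quad\alpha:=\tfrac{m-2}2,\quad\beta:=\tfrac1mS^{m/2},\quad\Phi(t):=\tfrac1{2^*}|t|^{2^*},\quad h:=b-\cm R_g.
\]
The solutions to \eqref{P} are the critical points of
\[
J(u):=\frac12\int_M(|\nabla u|^2+bu^2)\,dV_g-\int_M\Phi(u)\,dV_g,\qquad u\in H^1(M).
\]
A solution $u$ is \emph{nondegenerate} if $J''(u)$ has trivial kernel.

\begin{theorem}[Equidistributed bubbles]\label{gas}
Under the assumptions of Theorem \ref{main}, for every large multiple $N$ of $\#\Gamma$ there are a $\Gamma$-invariant solution $u$ to \eqref{P} and disjoint smoothly embedded closed balls $D_1,\dots,D_N$ such that, as $N\to\infty$,
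\begin{itemize}
\item[(a)] the diameters of the balls tend uniformly to $0$, and the balls become equidistributed with respect to $\varpi^{m/2}dV_g$;
\item[(b)] $u>0$ outside the interiors of the balls, and $\int_{M\smallsetminus\bigcup D_i}|u|^{2^*}dV_g=o(N)$;
\item[(c)] $\min_{D_i}u<0$ and $\int_{D_i}|u|^{2^*}dV_g=S^{m/2}+o(1)$, uniformly in $i$.
\end{itemize}
\end{theorem}

\begin{theorem}[Adding bubbles to a solution]\label{add}
Assume that $\max h>0$. Let $u_0$ be a nondegenerate solution to \eqref{P} which is either positive or identically zero. Then there are numbers $t_n\to0$ and solutions $u_n$ to \eqref{P} with potential $b+t_n$ such that $u_n\to u_0$ in $L^2(M)$ and $\min u_n\to-\infty$.
\end{theorem}

We also need a perturbation lemma.

\begin{lemma}\label{nondeg}
If $u\not\equiv0$ solves \eqref{P}, there are $\tilde b$ and $f$, arbitrarily close to $b$ and $1$ in $\cC^\infty(M)$, such that $fu$ is a nondegenerate solution for the potential $\tilde b$.
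\end{lemma}

\begin{proof}
For $\phi\in\cC_c^\infty(\{u\ne0\})$, the function $u_\epsilon:=(1+\epsilon\phi)u$ is a solution for the smooth potential which equals $|u_\epsilon|^{p-1}-\Delta_gu_\epsilon/u_\epsilon$ on $\{u\neq0\}$ and $b$ elsewhere. Let $H_\epsilon(\psi)$ be the corresponding Hessian evaluated at $(1+\epsilon\phi)\psi$. With $\zeta:=\psi/u$, integration by parts gives
\[
\partial_\epsilon H_\epsilon(\psi)\big|_{\epsilon=0}=\int_M\phi\left(2u^2|\nabla\zeta|^2-(p^2-1)|u|^{p+1}\zeta^2\right)dV_g.
\]
Suppose that $\psi\in\ker H_0$ and that this vanishes for all $\phi$. On a nodal domain $D$ we then have $|\nabla\zeta|\le C|\zeta|$. So $\zeta$ does not change sign in $D$, and it is bounded on each ball contained in $D$. The points of $\partial D$ touched by such balls are dense in $\partial D$. Hence $\psi=0$ on $\partial D$, and $u,\psi\in H^1_0(D)$. Testing their equations against each other gives $\int_D|u|^{p+1}\zeta\,dV_g=0$. Thus $\psi=0$ in $D$, and $\psi\equiv0$ by unique continuation.

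Consequently, if $\ker H_0\ne0$, then $\partial_\epsilon H_\epsilon|_{\epsilon=0}$ is nonzero on $\ker H_0$ for some $\phi$, and $\dim\ker H_\epsilon<\dim\ker H_0$ for small $\epsilon\neq0$. Finitely many such steps prove the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $u$ be given by Theorem \ref{gas}. The convergence of measures is immediate. The complement of the balls is connected, so it lies in one nodal domain. Every other nodal domain $D$ lies in some $D_i$. As $D_i$ is small, Sobolev's inequality yields
\[
\int_D|u|^{2^*}dV_g=\int_D(|\nabla u|^2+bu^2)\,dV_g\ge(S-o(1))\Big(\int_D|u|^{2^*}dV_g\Big)^{2/2^*}.
\]
So $\int_D|u|^{2^*}dV_g\ge S^{m/2}-o(1)$. By (c), each $D_i$ contains exactly one nodal domain.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
The $2$-jets of metrics with vanishing Weyl tensor form a closed submanifold of codimension $\frac1{12}m(m+1)(m+2)(m-3)>m$. By Thom's transversality theorem, $(H_2)$ holds for an open and dense set of metrics.
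\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{generic}}]
Let $\mathcal O_n$ be the set of potentials for which there is a nondegenerate nodal solution with $\max|u|>n$. It is open by the implicit function theorem, so it suffices to prove that it is dense. By Lemma \ref{nondeg}, we only need to approximate a given $b$ by potentials having some nodal solution with $\max|u|>n$. Adding a small constant to $b$, we may assume that $\max h\ne0$ and that $\Delta_g+b$ is invertible.

If $\max h<0$, Theorem \ref{main} applies. If $\max h>0$, Theorem \ref{add} with $u_0=0$ gives, for a nearby potential, a solution with $\min u<-n$. If it is not nodal, then $-u$ is a positive solution. In that case we make $-u$ nondegenerate by Lemma \ref{nondeg} and apply Theorem \ref{add} to it. The resulting solutions are eventually nodal, with arbitrarily large supremum norm.
\end{proof}

\section{The energy of one bubble}\label{sec:one}

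In Sections \ref{sec:one} to \ref{sec:max} we assume $(H_k)$, with $k\in\{1,2\}$. Then $m>4k+2$, that is,
\[
s:=2k/\alpha\in(0,1).
\]
Problem \eqref{P} and the measure $|u|^{2^*}dV_g$ are unchanged if $(g,h,u)$ is replaced by $(\varphi^{p-1}g,\varphi^{1-p}h,u/\varphi)$. So we may replace $g$ by $L^2\varpi g$, where $L$ is large. We still call this metric $g$, and we write $d$ for its distance and $\Vol$ for its volume. Now $h=-L^{-2}$ if $k=1$, while $h=0$ and $|\Weyl_g|_g=L^{-2}$ if $k=2$.

We use conformal normal coordinates \cite[Theorem 5.1]{lp}. For each $x\in M$ there is a conformal metric $g^x$, equal to $g$ at $x$, in whose normal coordinates $\xi$ at $x$ one has $\det g^x=1+O(|\xi/L|^7)$. Its scalar curvature vanishes at $x$ together with its gradient, and $\Delta_{g^x}R_{g^x}(x)=\frac16|\Weyl_g(x)|^2$. The construction is smooth in $x$ and commutes with isometries. Hence the potential associated with $g^x$ has the form
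\[
L^{-2k}\left(P_x(\xi)+O(|\xi|^{2k-1})\right),
\]
where $P_x$ is a homogeneous polynomial of degree $2k-2$ whose mean on the unit sphere is a negative constant, independent of $x$.

Let
\[
U(\xi):=[m(m-2)]^{\alpha/2}\Big(\frac{\lambda}{\lambda^2+|\xi|^2}\Big)^{\alpha},\qquad q:=\int_{\mathbb R^m}U^p=C\lambda^\alpha.
\]
We determine $\lambda$ and $L$ in terms of $N$ by
\begin{equation}\label{param}
\frac12L^{-2k}\int_{\mathbb R^m}P_xU^2=-\frac qs,\qquad Nq=\Vol.
\end{equation}
The first equation reads $L^{-2k}\lambda^{2k}=C\lambda^\alpha$. So $\lambda$ and $q$ are constant multiples of negative powers of $L$, and $L\to\infty$ as $N\to\infty$. Set
\[
\Lambda:=\log L,\qquad r:=q^{1/m}/\Lambda,\qquad\kappa:=U|_{|\xi|=r},\qquad\sigma:=e^{-\sqrt\Lambda}.
\]
Then $\kappa$ is comparable to $qr^{2-m}=\Lambda^mr^2$, and $\lambda/r^2$ is bounded by a negative power of $L$. The number $\sigma$ is smaller than every negative power of $\Lambda$ and larger than every negative power of $L$. The symbols $C$, $O(\cdot)$ and $o(\cdot)$ are uniform as $N\to\infty$, and
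\[
x\lesssim y\quad\text{means that}\quad x\le C\Lambda^Cy.
\]

For a smooth vector field $X$ on $M$ let $\langle X\rangle:=L^{-1}|X|+\sum_{j=1}^{10}|\nabla^jX|$. If $\langle X\rangle\le\sqrt\sigma$, then $\Psi:=\exp X$ is a diffeomorphism. We write $\Delta_X$ and $dV_X$ for the Laplacian and the volume form of $\Psi^*g$. We set $\cL_X:=\Delta_X+b\circ\Psi$ and denote its quadratic form by $Q_X$. The metric $\Psi^*g$ is a smooth function of $X/L$ and $\nabla X$. So it equals $g+o(1)$ in $\cC^9$, and its $j$-th derivative in a direction $X'$ is $O(\langle X'\rangle^j)$.

For $z\in M$ let $B_z:=B(z,r)$, let $\mu_z$ be the uniform probability measure on $\partial B_z$, and set
\[
\langle X\rangle_z:=\sup_{B_z}\langle X\rangle,\qquad|v|_z^2:=r^{-m}\int_{B_z}(|\nabla v|^2+v^2)\,dV_g.
\]
Let $Hv$ solve $\cL_XHv=0$ in $B_z$ with $Hv=v$ on $\partial B_z$, and put $v_z:=(Hv)(z)$. The balayage of $f\in L^1(B_z)$ is the measure on $\partial B_z$ defined by $\int\phi\,d(\Bal f)=\int_{B_z}fH\phi\,dV_X$. Finally, let
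\[
\Theta(x):=\min_{t>0}\,(tx-t^s/s),\qquad\text{so that}\quad\Theta'(x)=x^{-1/(1-s)}.
\]

\begin{lemma}\label{one}
There is $\delta>0$ with the following property. For $N$ large, $z\in M$, $\langle X\rangle\le\sqrt\sigma$ and $v\in H^1(B_z)$ with $|v-1|<2\delta$, there is $\omega_z\in H_0^1(B_z)$ such that
\[
\cB_z(v,X):=\frac12Q_X(\omega_z)-\int_{B_z}[\Phi(Hv+\omega_z)-\Phi(v)]\,dV_X
\]
is of class $\cC^2$ and satisfies:
\begin{itemize}
\item[(a)] $\partial_v\cB_z[\phi]=\int\phi\,d\nu_z+\int_{B_z}v^p\phi\,dV_X$, where
\[
\nu_z:=-\Bal\Phi'(Hv+\omega_z)=q\,(\Theta'(v_z)+o(1))\,\mu_z,
\]
and $o(1)$ holds in the scale invariant $\cC^{0,1/2}$-norm of $\partial B_z$.
\item[(b)] $|\partial_X\cB_z[X']|\le Cq\sigma|v|_z\langle X'\rangle_z$, and the second derivative of $\cB_z$ in the direction $(\phi,X')$ is bounded by
\[
C\Lambda^m\int_{B_z}\phi^2dV_g+Cq\sigma\left(|\phi|_z+|v|_z\langle X'\rangle_z\right)^2.
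\]
\item[(c)] If $v=1+o(1)$ and $|v-Hv|\le Cr^2$, then
\[
\cB_z=\beta+q\Theta(v(z))+\tfrac12q\kappa+o(q\kappa).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\textsc{Step 1: a chart.} Identify $B_z$ with $B:=\{|\xi|<r\}\subset T_zM$ by $\exp_z$. Let $x:=\Psi(z)$, let $O$ be the isometry in the polar decomposition of $d\Psi_z$, and let $E:=\Psi^{-1}\circ\exp_x^{g^x}\circ\,O$. Then $E(0)=0$ and $E=\mathrm{id}+o(1)$ in $\cC^8$. Fix a radial cut-off function $\theta$ which is $1$ for $|\xi|\le\frac12$ and $0$ for $|\xi|\ge\frac34$. For $t$ in a small fixed neighborhood of $1$,
\[
\chi(\xi):=\theta(\xi/r)E(t^{1/\alpha}\xi)+(1-\theta(\xi/r))\xi
\]
is a diffeomorphism of $B$. Write $\chi^*dV_X=\mathsf j\,d\xi$ and $\hat u:=\mathsf j^{1/2^*}u\circ\chi$. Then $\int\Phi(u)\,dV_X=\int\Phi(\hat u)\,d\xi$, and $Q_X$ becomes on $H_0^1(B)$ the quadratic form $\hat Q$ of an operator
\[
\hat\cL=-\partial_i(\hat g^{ij}\partial_j)+\hat b,\qquad|\hat g^{ij}-\delta^{ij}|+r|\nabla\hat g^{ij}|+r^2|\hat b|\le C\eta,
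\]
where $\eta:=|t-1|+o(1)$. For $|\xi|\le r/2$ we are in dilated conformal normal coordinates. There the Laplacian of a radial function is the Euclidean one, up to the error in $\det g^x$. So $W:=U-\kappa\in H_0^1(B)$ satisfies
\begin{equation}\label{LW}
\hat\cL W=U^p+L^{-2k}\left(t^sP_x+O(|\xi|^{2k-1})\right)U+O(\eta\kappa r^{-2}).
\end{equation}
Let $\hh:=\widehat{Hv}$. This function is bounded, $\hat\cL\hh=0$, and $\hh(0)=tv_z$.

\textsc{Step 2: reduction.} Let $Z_0:=\theta(\xi/\lambda)U^{p-1}\lambda\partial_\lambda U$ and $Z_l:=\theta(\xi/\lambda)U^{p-1}\lambda\partial_lU$ for $1\le l\le m$. On the space of all $\psi\in H_0^1(B)$ with $\int Z_l\psi=0$ for $0\le l\le m$, consider
\[
I(\psi):=\frac12\hat Q(\psi-W)-\int_B[\Phi(\hh-W+\psi)-\Phi(\hh)].
\]
The kernel of $\Delta-pU^{p-1}$ in $D^{1,2}(\mathbb R^m)$ is spanned by $\partial_\lambda U$ and the $\partial_lU$; see \cite{be}. As $r/\lambda\to\infty$, it follows that $I''(0)$ is uniformly invertible on this space if $\eta$ is small.

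We have $|\Phi'(\hh-W)+U^p|\le C(1+U^{p-1})$. In $L^{2m/(m+2)}(B)$, the functions $L^{-2k}|\xi|^{2k-2}U$, $1$ and $U^{p-1}$ have norms $O(q)$, $O(r^{(m+2)/2})$ and $O(\lambda^2r^{(m-6)/2})$, because $m>4k+2$. All three are $o(\sqrt{q\kappa})$. By \eqref{LW} and the implicit function theorem, $I$ has a unique small critical point $\psi$, and
\begin{equation}\label{psi}
\|\nabla\psi\|_{L^2}\le C\eta\sqrt{q\kappa}.
\end{equation}
The critical value $\mathcal I(v,X,t)$ is of class $\cC^2$, and $\hat u:=\hh-W+\psi$ solves
\begin{equation}\label{mult}
\hat\cL\hat u-\Phi'(\hat u)=\sum_{l=0}^m\mathsf c^lZ_l
\end{equation}
for some numbers $\mathsf c^l$.

\textsc{Step 3: expansions.} For bounded $y$ one has
\[
|\Phi(y-U)-\Phi(U)+U^py-\Phi(y)|\le CU.
\]
We apply this with $y=\hh+\kappa$, noting that $\int_BU\le Cqr^2=o(q\kappa)$. Since $U$ is radial, Taylor's formula gives $\int_BU^p\hh=q\hh(0)+O(q\Lambda\lambda^2r^{-2})=qtv_z+o(q\kappa)$. From \eqref{LW} and \eqref{param} we get
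\[
\hat Q(W)=S^{m/2}-q\kappa-2qt^s/s+O(\eta q\kappa).
\]
Together with \eqref{psi}, this yields
\begin{equation}\label{value}
\mathcal I=\beta+q(tv_z-t^s/s)+\tfrac12q\kappa+O(\eta q\kappa).
\end{equation}

Next, let $\partial$ denote the derivative in a direction $(\phi,X',t')$, let $j\in\{1,2\}$, and set
\[
\mathsf n:=|\phi|_z+|v|_z\langle X'\rangle_z+|t'|,\qquad\|f\|_\sharp:=r^{-\alpha}\|f\|_{L^{2^*}(B)}+\sup_{|\xi|\le r/2}(|f|+r|\nabla f|).
\]
Elliptic estimates give $\|\partial^j\hh\|_\sharp\le C\mathsf n^j$. The term $|t'|$ needs no factor $|v|_z$, because changing $t$ only reparametrizes the bounded function $Hv$ away from $\partial B$. Formula \eqref{LW} may be differentiated, and its last term then becomes $O(\kappa r^{-2}\mathsf n^j)$. As the mean of $P_x$ is constant, we obtain
\begin{gather*}
\|(\partial^j\hat\cL)(\psi-W)\|_{H^{-1}}\le C\sqrt{q\kappa}\,\mathsf n^j,\\
\tfrac12(\partial^j\hat Q)(\psi-W)=-q\,\partial^j(t^s/s)+O(q\kappa\mathsf n^j).
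\end{gather*}
For the nonlinear term we use the pointwise bounds
\begin{gather*}
|\Phi'(\hat u)-\Phi'(\hh)+U^p|\le C\left(U^{p-1}+(1+U^{p-1})|\psi|+|\psi|^p\right),\\
|\Phi''(\hat u)-\Phi''(\hh)|\le C\left(U^{p-1}+|\psi|^{p-1}\right).
\end{gather*}
Since $U^{p-1}\le\sigma r^4|\xi|^{-4}$ and $\|\psi\|_{L^{2^*}}^{p-1}\le\sigma r^2$, H\"older's inequality gives
\begin{gather*}
\int_B[\Phi'(\hat u)-\Phi'(\hh)]f=-qf(0)+O(q\sigma\|f\|_\sharp),\\
\int_B|\Phi''(\hat u)-\Phi''(\hh)|f^2\le Cq\sigma\|f\|_\sharp^2,\qquad\|\Phi''(\hat u)f\|_{H^{-1}}\le C\sqrt{q\kappa}\,\|f\|_\sharp.
\end{gather*}
Now $\partial\mathcal I$ is the derivative of $I$ at fixed $\psi$. The same is true of $\partial^2\mathcal I$, up to an error $O(\|\partial I'(\psi)\|_{H^{-1}}^2)=O(q\kappa\mathsf n^2)$. Taking $f=\partial^j\hh$ above, we conclude that
\begin{equation}\label{der}
\partial^j\mathcal I=q\,\partial^j(tv_z-t^s/s)+O(q\sigma\mathsf n^j),\qquad j=1,2.
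\end{equation}

\textsc{Step 4: conclusion.} If $\delta$ is small, \eqref{der} shows that $t\mapsto\mathcal I$ has a unique minimum point $t=\Theta'(v_z)+O(\sigma)$, at which $\partial_t^2\mathcal I\ge q/C$. We fix this $t$ and define $\omega_z$ by $\hat\omega_z=\psi-W$. Then
\[
\cB_z=\min_t\mathcal I+\int_{B_z}[\Phi(v)-\Phi(Hv)]\,dV_X,
\]
and (c) follows from \eqref{value}.

The operator $H$ preserves constants up to $O(r^2)$, and this may be differentiated in $X$. So Poincar\'e's inequality gives
\[
Hv=v+O(r|v|_z),\qquad\partial(Hv)=\phi+O(r\mathsf n),\qquad\partial^2(Hv)=O(r\mathsf n^2)
\]
in the norm $r^{-m/2}\|\cdot\|_{L^2(B_z)}$. Likewise, $\partial v_z$ is the mean of $\phi$ on $B_z$ up to $O(r\mathsf n)$, and $\partial^2v_z=O(r\mathsf n^2)$. These estimates and \eqref{der} prove (b).

The formula for $\partial_v\cB_z$ holds because $I$ is stationary in $\psi$ and $t$. On $\{r/4<|\xi|<r\}$ we have $\cL_X\omega_z=\Phi'(Hv+\omega_z)$, and the $L^{2^*}$-norm of $\omega_z$ there is $O(\kappa r^\alpha)=o(1)$. Elliptic regularity gives
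\begin{equation}\label{annulus}
|\omega_z|+r|\nabla\omega_z|\le C\kappa\qquad\text{for }r/3\le|\xi|\le r.
\end{equation}
So $\Phi'(Hv+\omega_z)$ is bounded in this region, and it contributes $O(r)=o(qr^{1-m})$ to the density of $\nu_z$. In the rest of $B_z$, the pointwise bounds of Step 3 show that $-\Phi'(Hv+\omega_z)dV_X$ is, up to $o(q)$ in total variation, a positive measure of mass $qt$ supported within $o(r)$ of $z$. The harmonic measure of $z$ is $(1+o(1))\mu_z$, and (a) follows.
\end{proof}

This construction involves only the restrictions of $\Psi\circ\exp_z$ and $v\circ\exp_z$ to $B$, and it commutes with the action of $\Gamma$.

\section{Convexity}\label{sec:convex}

Let $K:=\Lambda^{m+1}$ and $\ell:=1/K$. We write $\bar\phi$ for the mean of $\phi$ on $(M,g)$, and $\|\phi\|^2:=\int_M(|\nabla\phi|^2+\phi^2)\,dV_g$. Define
\[
X_\phi:=K\,\nabla\Delta_g^{-1}(1+\ell^2\Delta_g)e^{-2\ell^2\Delta_g}(\phi-\bar\phi).
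\]
Since $(1+x)e^{-2x}\ge1-2x$ for $x\ge0$, the spectral theorem gives
\begin{equation}\label{symbol}
-\int_M\phi\,\dv_gX_\phi\,dV_g\ge K\int_M(\phi-\bar\phi)^2dV_g-\frac2K\int_M|\nabla\phi|^2dV_g.
\end{equation}

We use the classical bounds for the heat kernel $\mathsf p_t$ of a closed manifold:
\begin{equation}\label{heat}
|\nabla_x^j\mathsf p_t(x,y)|\le Ct^{-\frac{m+j}2}e^{-d(x,y)^2/(Ct)},\qquad\mathsf p_t(x,y)\ge C^{-1}t^{-\frac m2}e^{-Cd(x,y)^2/t}.
\end{equation}
They hold for $t\le L^2$, and the first one holds for all $t>0$ if $j\ge1$. By scaling, $C$ does not depend on $L$. The operator $\phi\mapsto X_\phi$ has kernel $K\int_{2\ell^2}^\infty\nabla\mathsf p_t\,dt+K\ell^2\nabla\mathsf p_{2\ell^2}$. As $d\le CL$, it follows that
\[
\langle X_\phi\rangle(x)\lesssim[\phi](x):=\int_M\frac{|\phi(y)|}{(1+d(x,y))^m}\,dV_g(y).
\]
The function $[\phi]$ varies by a bounded factor on each unit ball. It satisfies $\|[\phi]\|_{L^j}\lesssim\|\phi\|_{L^j}$ for $j=1,2,\infty$, and $\|[\phi]\|_{L^\infty}\le C\|\phi\|_{L^2}$.

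A \emph{configuration} is a set $Y\subset M$ of $N$ points, at mutual distances at least $3r$, which is a union of free $\Gamma$-orbits. Configurations exist because $Nr^m=o(\Vol)$, and they form a compact space. For $|A-1|\le\delta$ let
\[
\cC_A:=\{v\in H^1(M):|v-A|\le\sigma\}.
\]
If $v\in\cC_A$, then $\langle X_v\rangle=\langle X_{v-A}\rangle\lesssim\sigma$. So we may define
\begin{align*}
\cG(v,X)&:=\frac12Q_X(v)-\int_M\Phi(v)\,dV_X+\sum_{y\in Y}\cB_y(v,X),\\
\cF_{Y,A}(v)&:=\cG(v,X_v)+\frac K2\Vol\,(\bar v-A)^2.
\end{align*}
We also set $\Omega:=M\smallsetminus\bigcup_{y\in Y}\overline{B_y}$, $\nu:=\sum_{y\in Y}\nu_y$, and
\[
D(v):=\sup_{x\in M}\int_{B(x,1)}|\nabla v|^2dV_g.
\]

\begin{lemma}\label{convex}
For $N$ large, $\cF_{Y,A}$ has a unique minimizer $v$ in $\cC_A$. It is $\Gamma$-invariant and, with $X:=X_v$, the following statements hold.
\begin{itemize}
\item[(a)] $D(v)\lesssim\sigma$. For every $v'\in\cC_A$ with $D(v')\le\sqrt\sigma$,
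\[
\cF_{Y,A}(v')\ge\cF_{Y,A}(v)+\tfrac12(1-o(1))\|v'-v\|^2.
\]
\item[(b)] The function $e$ defined by
\[
\int_Me\phi\,dV_X=-\partial_X\cG(v,X)[X_\phi]-K(\bar v-A)\int_M\phi\,dV_g
\]
satisfies $|e|\lesssim\sigma$, and $\varrho:=\cF_{Y,A}'(v)$ is given by
\begin{equation}\label{EL}
\varrho=\cL_Xv-v^p1_\Omega+\nu-e.
\end{equation}
\item[(c)] $-C-\nu\le\Delta_Xv\le C$ and $\|v\|_{\cC^{0,1/2}}\lesssim1$. Moreover, $\varrho\le0$ on $\{v>A-\sigma\}$ and $\varrho\ge0$ on $\{v<A+\sigma\}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $v_n\rightharpoonup v$ in $\cC_A$, then $X_{v_n}\to X_v$ smoothly and $Hv_n\to Hv$ in every $L^j$ with $j<\infty$. So $\cF_{Y,A}$ is weakly lower semicontinuous, and a minimizer exists.

The balls $B_y$ are disjoint and $q=\Lambda^mr^m$. Hence, for $v\in\cC_A$ and $x\in M$,
\begin{equation}\label{count}
\nu(B(x,2))\lesssim1,\qquad\sum_{y\in Y\cap B(x,1)}q|v|_y^2\lesssim1+D(v).
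\end{equation}
The total volume $\int_MdV_X$ does not depend on $X$. So, when differentiating with respect to $X$ alone, we may replace $\Phi(v)$ by $\Phi(v)-\Phi(A)=O(\sigma)$. By Lemma \ref{one}(b) and \eqref{count},
\[
|\partial_X\cG[X_\phi]|\lesssim(\sigma+D(v))\int_M[\phi]\,dV_g\lesssim(\sigma+D(v))\|\phi\|_{L^1}.
\]
Thus $|e|\lesssim\sigma+D(v)$, and \eqref{EL} follows from Lemma \ref{one}(a).

A minimizer satisfies $\varrho[v'-v]\ge0$ for all $v'\in\cC_A$. Take $v'=v-\zeta^2(v-A)$, where $\zeta$ is a cut-off function between $B(x,1)$ and $B(x,2)$. This gives $D(v)\lesssim\sigma(1+D(v))$. So $D(v)\lesssim\sigma$ for every minimizer, and (b) holds.

Next we estimate $\cF_{Y,A}''(v)[\phi,\phi]$ on the convex set $\{v\in\cC_A:D(v)\le\sqrt\sigma\}$. The term $\frac12Q_{X_v}(v)$ contributes $\int|\nabla\phi|^2+o(\|\phi\|^2)$, because $\int[\phi]^2|\nabla v|^2\lesssim\sqrt\sigma\|\phi\|^2$. By the remark on the total volume, the term $-\int\Phi(v)\,dV_{X_v}$ contributes
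\[
-pA^{p-1}\int_M\phi^2dV_g-2A^p\int_M\phi\,\dv_gX_\phi\,dV_g+o(\|\phi\|^2).
\]
By Lemma \ref{one}(b) and \eqref{count}, the terms $\cB_y$ together contribute at least $-C\Lambda^m\int\phi^2-o(\|\phi\|^2)$. The last term of $\cF_{Y,A}$ contributes $K\Vol\bar\phi^2$. Using \eqref{symbol}, we get
\[
\cF_{Y,A}''(v)[\phi,\phi]\ge\int_M\left(|\nabla\phi|^2+(K-C\Lambda^m)\phi^2\right)dV_g-o(\|\phi\|^2)\ge(1-o(1))\|\phi\|^2.
\]
This proves (a), uniqueness and, therefore, $\Gamma$-invariance.

For (c) we use the Lewy--Stampacchia argument. If $\phi\ge0$ is smooth, then $-\phi\min\{1,(v-A+\sigma)/\epsilon\}$ is an admissible direction at $v$. Letting $\epsilon\to0$ in the resulting inequality gives $\Delta_Xv\le C$. The other obstacle gives $\Delta_Xv\ge-C-\nu$. Consequently $|\Delta_Xv|(B(x,\rho))\lesssim\rho^{m-1}$ for $\rho\le1$, which implies the H\"older bound. The signs of $\varrho$ follow from the continuity of $v$.
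\end{proof}

\section{Maximal configurations}\label{sec:max}

The function $(Y,A)\mapsto\min_{\cC_A}\cF_{Y,A}$ is upper semicontinuous on a compact space. We fix a maximum point $(Y,A)$, with minimizer $v$, and we set $X:=X_v$ and $\Psi:=\exp X$.

We shall use the following remark twice. Let $(Y_\epsilon,A_\epsilon)$, $\epsilon\ge0$, be a smooth admissible variation of $(Y,A)$. Identify $\cC_{A_\epsilon}$ with $\cC_A$, either by adding a constant or by a smooth family of diffeomorphisms which carry the balls along, preserving their normal coordinates. We obtain functionals $F_\epsilon$ on $\cC_A$ with minimizers $v_\epsilon$. By Lemma \ref{convex}(a), $v_\epsilon\to v$ in $H^1(M)$. Since $F_\epsilon(v_\epsilon)\le F_0(v)\le F_0(v_\epsilon)$, it follows that
\begin{equation}\label{danskin}
\partial_\epsilon F_\epsilon(v)\big|_{\epsilon=0}\le0.
\end{equation}

We show first that none of the constraints is active.

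\begin{lemma}\label{free}
For $N$ large we have $A=1+o(1)$, $\bar v=A$, $\varrho=0$ and $|\nabla v|\lesssim\sqrt\sigma$. The mutual distances of the points of $Y$ are larger than $3r$.
\end{lemma}

\begin{proof}
If $A$ and $v$ are increased by the same constant, the derivative of the functional is
\[
\partial_v\cG[1]=\Vol\,(\Theta'(A)-A^p+o(1)),
\]
by Lemma \ref{one}(a) and \eqref{param}. So \eqref{danskin} shows that $|A-1|<\delta$, that $\partial_v\cG[1]=0$, and that $A=1+o(1)$. In particular,
\begin{equation}\label{mass}
\varrho[1]=K\Vol\,(\bar v-A),\qquad\nu_y=(1+o(1))\,q\mu_y.
\end{equation}

Set $G(x,y):=\min\{1,(r/d(x,y))^{m-2}\}$ and $\iota(y):=\sum_{\gamma\in\Gamma\smallsetminus\{1\}}G(y,\gamma y)$. By Newton's theorem, the potential of $q\mu_y$ at $x$ is $\kappa(G(x,y)+o(1))$.

\textsc{Claim 1.} \emph{If $v(x)\ge A-\sigma/2$ and $Y'\subset Y$ has at most $\#\Gamma+1$ points, then}
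\[
v(x)\le\max v-\kappa\sum_{y\in Y'}G(x,y)+o(\kappa).
\]

Indeed, the H\"older bound gives $v>A-\sigma$ in $B(x,\Lambda r)$, so $\Delta_Xv\le C-\nu$ there. The claim follows from Green's representation in this ball, because $\Lambda^2r^2=o(\kappa)$.

\textsc{Claim 2.} \emph{If $\max v\ge A-\sigma/2$ then, for every $y\in Y$,}
\[
v(y)\ge\max v-\kappa\left(1+\tfrac12\iota(y)+o(1)\right).
\]

Let $z_0$ be a maximum point of $v$. By Claim 1, $R:=\frac14\min\{\Lambda,d(z_0,Y)/r\}\to\infty$. In $B(z_0,2Rr)$ we have $|\Delta_Xv|\le C$. Harnack's inequality, applied to $\max v-v$, gives $v\ge\max v-o(\kappa)$ in $B(z_0,Rr)$. The fixed point set of each $\gamma\ne1$ is a submanifold of positive codimension. So there is $z\in B(z_0,Rr)$ with $d(z,\gamma z)\ge Rr/C$ for all $\gamma\ne1$. In particular, $\iota(z)=o(1)$.

Replacing $\Gamma y$ by $\Gamma z$ we get another configuration. Let $v+\phi$ be its minimizer in $\cC_A$. By maximality and Lemma \ref{convex}(a),
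\begin{equation}\label{exchange}
0\ge\tfrac12(1-o(1))\|\phi\|^2+\sum_{\gamma\in\Gamma}(\cB_{\gamma z}-\cB_{\gamma y})(v+\phi,X_{v+\phi}).
\end{equation}
Let $(\cdot,\cdot)_*$ be the scalar product dual to $\|\cdot\|$. It is given by the Green function of $\Delta_g+1$. Hence $q^2(\mu_x,\mu_{x'})_*=q\kappa(G(x,x')+o(1))$ for $x,x'\in\Gamma y\cup\Gamma z$.

For such $x$ we integrate the derivative of $\cB_x$ along the segment from $v$ to $v+\phi$. We use Lemma \ref{one}(a),(b) and the bounds
\[
q\int|\phi|\,d\mu_x\le C\sqrt{q\kappa}\,\|\phi\|,\qquad\int_{B_x}|\phi|\le Cr^{\frac{m+2}2}\|\phi\|,\qquad\langle X_\phi\rangle\lesssim\|\phi\|.
\]
Along the segment, $|\cdot|_x\le Cr^{-1}+r^{-m/2}\|\phi\|$, by Caccioppoli's inequality for $v$ in $B(x,2r)$ and Lemma \ref{convex}(c). At the initial point Lemma \ref{one}(c) applies, because $|\cL_Xv|\le C$ in $B_x$. We obtain
\[
\cB_x(v+\phi,X_{v+\phi})=\beta+\tfrac12q\kappa+q\Theta(v(x))+q\int\phi\,d\mu_x+o(q\kappa+\|\phi\|^2).
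\]
Inserting this into \eqref{exchange} and completing the square, we get
\begin{align*}
\#\Gamma\,q\,[\Theta(v(z))-\Theta(v(y))]&\le\frac{q^2}2\Big\|\sum_\gamma(\mu_{\gamma z}-\mu_{\gamma y})\Big\|_*^2+o(q\kappa)\\
&\le\#\Gamma\,q\kappa\left(1+\tfrac12\iota(y)+o(1)\right).
\end{align*}
As $\Theta'=1+o(1)$ on the range of $v$, Claim 2 follows.

Now we show that $\max v-\min v\le\sigma/2$. This is clear if $v$ is constant or if $\max v<A-\sigma/2$. Otherwise, $\varrho\ge0$ near a minimum point of $v$. This point is not in $\Omega$, since \eqref{EL} would give $\Delta_Xv\ge\frac12$ near it. So it lies in some $\overline{B_y}$. Claim 2 and the H\"older bound then give $\min v\ge\max v-o(\sigma)$.

If $\bar v\ge A$, it follows that $v\ge A-\sigma/2$, and so $\varrho\le0$ on $M$. By \eqref{mass}, $\varrho=0$ and $\bar v=A$. The case $\bar v\le A$ is symmetric.

Both claims now apply at every $y\in Y$. Claim 1 with $Y'=\Gamma y$, compared with Claim 2, gives $\iota(y)=o(1)$. With $Y'=\Gamma y\cup\{y'\}$ it gives $G(y,y')=o(1)$ for every $y'\in Y\smallsetminus\Gamma y$. So all mutual distances exceed $3r$.

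Finally, $\Delta_Xv+\nu$ is bounded. Since $\nu_y$ has a H\"older density, the gradient of its potential is $O(q(r+d(\cdot,y))^{1-m})$. Green's representation in balls of radius $\rho\in[r,1]$ therefore gives $|\nabla v|\lesssim\sigma/\rho+\rho$. We take $\rho=\sqrt\sigma$.
\end{proof}

Define $u:=v$ outside the balls and $u:=Hv+\omega_y$ in $B_y$. Let $\mathsf m_y:=\cL_Xu-\Phi'(u)$ in $B_y$. By \eqref{mult}, this function is determined by multipliers $\mathsf c_y=(\mathsf c_y^0,\dots,\mathsf c_y^m)$, it is supported near $y$, and $\|\mathsf m_y\|_{L^1}\le Cq|\mathsf c_y|$. Since $\varrho=0$, we have $\cL_X(v-Hv)=e$ in $B_y$. If $w\in H_0^1(B_y)$ solves $\cL_Xw=f$ in $B_y$, its extension by zero solves $\cL_Xw=f-\Bal f$ in $M$. So \eqref{EL} yields
\begin{equation}\label{residual}
\cL_Xu-\Phi'(u)=e1_\Omega+\sum_{y\in Y}\left[\mathsf m_y+\Bal(e1_{B_y}-\mathsf m_y)\right]\quad\text{in }M.
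\end{equation}
It remains to prove that $e$ and the multipliers vanish. Set
\[
T\phi(x):=\|X_\phi\|_{\cC^{10}(B(x,\ell))}.
\]

\begin{lemma}\label{ineq}
If $e=0$, then $\mathsf c_y=0$ for all $y\in Y$. Moreover,
\[
\Big|\int_Me\phi\,dV_X\Big|\le\sigma^{1/3}\int_M|e|\,T\phi\,dV_X\qquad\text{for every }\phi\in L^2(M).
\]
\end{lemma}

\begin{proof}
Let $\tau_\epsilon$ be a family of diffeomorphisms with $\tau_0=\mathrm{id}$ and initial velocity $V$. Let $\cG'[V]$ be the derivative of $\cG$ when $\Psi$ is replaced by $\Psi\circ\tau_\epsilon$, with $Y$ and $v$ fixed. Put $n_V:=|V|$ in $\Omega$ and $n_V:=\|V\|_{\cC^{10}(B_y)}$ in $B_y$. We claim that, for a constant $C_1>0$,
\begin{equation}\label{inner}
\cG'[V]=\frac1\lambda\sum_{y\in Y}\Big(C_1\sum_{l=1}^m\mathsf c_y^lV^l(y)+o(1)|\mathsf c_y|n_V(y)\Big)+O(\sigma^{2/5})\int_M|e|n_V\,dV_X.
\end{equation}

Since $Hv$ is $Q_X$-orthogonal to $H_0^1(B_y)$, we have
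\[
\cG=J(u\circ\Psi^{-1})+\frac12\sum_{y\in Y}Q_X\big((v-Hv)1_{B_y}\big).
\]
The equation $\cL_X(v-Hv)=e$ shows that $|\nabla(v-Hv)|\le Cr$ and $\|v-Hv\|_{W^{1,1}(B_y)}\le Cr\int_{B_y}|e|$. On $B_y$, the derivative of $Q_X(v-Hv)=Q_X(v)-Q_X(Hv)$ is $\dot Q_X(v-Hv,v+Hv)$, where the dot acts on the coefficients. This is $O(r)\,n_V(y)\int_{B_y}|e|$.

When differentiating $J(u\circ\Psi^{-1})$ we may freeze the stationary parameters $t$ and $\psi$ of Lemma \ref{one}. Let $u_\epsilon$ be the resulting functions, and let $\dot u:=\partial_\epsilon u_\epsilon|_{\epsilon=0}-Vu$. The function $u$ is $\cC^1$ up to each side of the spheres $\partial B_y$, and $\cL_Xu$ is bounded away from them. Integrating by parts on each side, we find that the derivative is the integral of $\dot u$ against the measure \eqref{residual}, where $Vu$ on a sphere means the average of its two one-sided values.

On $\overline\Omega$ we have $u_\epsilon=v$. So $|\dot u|\lesssim\sqrt\sigma|V|$ there, by Lemma \ref{free} and \eqref{annulus}. Hence the terms of \eqref{residual} other than $\mathsf m_y$ contribute only to the errors in \eqref{inner}.

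On the support of $\mathsf m_y$ we use the chart of Lemma \ref{one}. Let $\hat V$ be the velocity of this chart as a map into $M$, written in the chart itself. Then $\hat V(0)=V(y)+o(|V(y)|)$ and $|\nabla\hat V|\le Cn_V(y)$, and $\dot u$ is represented by
\[
\partial_\epsilon\hh-\hat V\cdot\nabla\hat u-\tfrac1{2^*}(\dv\hat V)\hat u,\qquad\hat u=\hh-W+\psi.
\]
We integrate this against $\sum_l\mathsf c_y^lZ_l$. The term $\hat V(0)\cdot\nabla U$ gives $C_1\lambda^{-1}\sum_{l\ge1}\mathsf c_y^l\hat V^l(0)$. By \eqref{psi}, the remaining terms give $o(\lambda^{-1})|\mathsf c_y|n_V(y)$. This proves \eqref{inner}.

The same computation applies to the variation of $t$ in one ball, for which $\hat V=\xi/(\alpha t)$. Its leading term is a nonzero multiple of $\mathsf c_y^0\int Z_0\,\lambda\partial_\lambda U$. So stationarity in $t$ gives $\mathsf c_y^0=o(|\mathsf c_y|)$.

Now move a point $y\in Y$ with unit velocity $w$. Choose $\tau_\epsilon$ to carry $B_y$ along, preserving normal coordinates, and to be the identity outside $B(y,3r/2)$. Then $V(y)=w$ and $n_V\le C$. If $v$ is replaced by $v\circ\tau_\epsilon^{-1}$, the derivative of $\cF$ is
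\[
\cG'[V]-\partial_X\cG[X_{Vv}]=\cG'[V]+\int_Me\,Vv\,dV_X.
\]
By Lemma \ref{free}, the orbit $\Gamma y$ can be moved equivariantly in any direction, and each of its points contributes this same amount. So it vanishes, by \eqref{danskin}. As $w$ is arbitrary, \eqref{inner} gives
\begin{equation}\label{cy}
\lambda^{-1}|\mathsf c_y|\le C\sigma^{2/5}\int_{B(y,3r/2)}|e|\,dV_X.
\end{equation}
This proves the first assertion.

Finally, the variation $X+\epsilon X_\phi$ corresponds to a field $V$ with $\cG'[V]=-\int e\phi\,dV_X$. It satisfies $n_V\le CT\phi$ on $M$, and $n_V(y)\le CT\phi$ on $B(y,3r/2)$. These balls are disjoint, so the second assertion follows from \eqref{inner} and \eqref{cy}.
\end{proof}

The operator $\sigma^{1/3}T$ is not small, because $X_\phi$ may be as large as $L\|\phi\|_{L^\infty}$. The following maximum principle replaces smallness.

\begin{lemma}\label{mp}
If $N$ is large and $\phi\in L^2(M)$ satisfies $|\phi|\le\sigma^{1/3}T\phi$, then $\phi=0$.
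\end{lemma}

\begin{proof}
We may assume that $\bar\phi\ge0$. Write $X_\phi=\nabla e^{-\ell^2\Delta_g}w$, where
\[
w:=K\Delta_g^{-1}(1+\ell^2\Delta_g)e^{-\ell^2\Delta_g}(\phi-\bar\phi)+\mathrm{const}
\]
and the constant is chosen so that $\max w=w(x_0)=0$. Let
\[
\mathcal R:=(1+\ell^2\Delta_g)^{-1}=\int_0^\infty e^{-t}e^{-t\ell^2\Delta_g}\,dt.
\]
Then $w-\mathcal Rw=K\ell^2(e^{-\ell^2\Delta_g}\phi-\bar\phi)$. We evaluate this identity at $x_0$, and use first the upper bounds and then the lower bound in \eqref{heat}. This gives
\begin{align*}
\mathcal R|w|(x_0)&\le K\ell^2\sigma^{1/3}\big(e^{-\ell^2\Delta_g}T\phi\big)(x_0)\\
&\lesssim\sigma^{1/3}\int_Me^{-d(x_0,\cdot)^2/(C\ell^2)}|w|\,dV_g\lesssim\sigma^{1/3}\,\mathcal R|w|(x_0).
\end{align*}
So $\mathcal R|w|(x_0)=0$. Hence $w=0$, $T\phi=0$ and $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gas}]
The map $\mathcal T\phi:=\operatorname{sgn}(e)(1+\sigma^{1/3}T\phi)$ is continuous and compact on $L^2(M)$. The solutions of $\phi=\vartheta\mathcal T\phi$, with $\vartheta\in[0,1]$, form a bounded set. Otherwise, a normalized sequence of them would converge to a nonzero function with $|\phi|\le\sigma^{1/3}T\phi$, contradicting Lemma \ref{mp}. By Schaefer's theorem, $\mathcal T$ has a fixed point $\phi$. Lemma \ref{ineq} gives
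\[
\int_M|e|(1+\sigma^{1/3}T\phi)\,dV_X=\int_Me\phi\,dV_X\le\sigma^{1/3}\int_M|e|\,T\phi\,dV_X.
\]
Thus $e=0$, all multipliers vanish, and \eqref{residual} shows that $u\circ\Psi^{-1}$ is a $\Gamma$-invariant solution to \eqref{P}.

Set $D_y:=\Psi(\overline{B_y})$. Since $u=1+o(1)$ on $\overline\Omega$ and $\Vol=Nq=o(N)$, statement (b) holds. In each ball, $\hat u=-U+o(1)$ in $L^{2^*}$, which gives (c). Testing \eqref{EL} with a fixed $\varphi\in\cC^\infty(M)$, we get
\[
q\sum_{y\in Y}\varphi(y)=\int_M\varphi\,dV_g+o(\Vol).
\]
In the original metric $\Psi$ tends uniformly to the identity, and $dV_g$ is a constant multiple of $\varpi^{m/2}$ times the original volume form. This proves (a).
\end{proof}

\section{A minimax principle}\label{sec:minimax}

In this section we prove Theorem \ref{add}. The metric is the original one, and the notation of Sections \ref{sec:one} to \ref{sec:max} is no longer in force. For small $t\ge0$, let $J_t$ be the functional with potential $b+t$, and let $u_t$ be the branch of solutions through $u_0$.

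Fix a smooth function $\rho$ on $M\times M$ which is positive off the diagonal and equals $d^2$ near it. For $z=(x_i,\lambda_i)_{i=1}^N\in(M\times(0,1))^N$ set
\[
W_i:=[m(m-2)]^{\alpha/2}\Big(\frac{\lambda_i}{\lambda_i^2+\rho(x_i,\cdot)}\Big)^\alpha,\qquad\Sigma:=\sum_iW_i,
\]
\[
D:=\sum_i\lambda_i^2,\qquad I:=\sum_{i\ne j}\int_MW_i^pW_j,\qquad E:=D+I.
\]
The parameter space carries the metric $\sum_i\lambda_i^{-2}(dx_i^2+d\lambda_i^2)$. Let $Z_{il}$, $0\le l\le m$, be the derivatives of $W_i$ in an orthonormal frame of the $i$-th factor, and let $\cZ$ be the span of all of them. Then
\[
|Z_{il}|\le CW_i,\qquad\Delta_gW_i=W_i^p+O(W_i),\qquad\Delta_gZ_{il}=pW_i^{p-1}Z_{il}+O(W_i).
\]
Fix $C_0>0$ such that $(\Delta_g+C_0)W_i\ge W_i^p$, and give $H^1(M)$ the scalar product $\langle\cdot,\cdot\rangle$ of $\Delta_g+C_0$. Below, all constants are independent of $N$, and $o(\cdot)$ refers to $E+t\to0$. A reduction which is uniform in $N$ was obtained for the Neumann problem in \cite{yz}. We need the following version.

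\begin{lemma}\label{red}
There is $\delta>0$, independent of $N$, such that for $E<\delta$ and $0\le t<\delta$ there is $\psi\in\cZ^\perp$, of class $\cC^1$ in $(t,z)$, with $\|\psi\|^2=o(E)$ and the following properties. Set $u_{t,z}:=u_t-\Sigma+\psi$ and $F_t(z):=J_t(u_{t,z})-J_t(u_t)-N\beta$. Then, for a constant $C_2>0$,
\begin{equation}\label{F}
F_t=C_2\sum_i(h(x_i)+t)\lambda_i^2-\tfrac12I+o(E),\qquad\partial_tF_t\ge D/C-o(E).
\end{equation}
Moreover, $\|J_t'(u_{t,z})\|\le C|\nabla F_t(z)|$.
\end{lemma}

\begin{proof}
\textsc{Step 1: interactions.} With $d_{ij}:=\lambda_i+\lambda_j+d(x_i,x_j)$, direct integration gives
\begin{equation}\label{pair}
\int W_iW_j\le C(\lambda_i\lambda_j)^\alpha d_{ij}^{4-m},\qquad\int W_i^pW_j\ge C^{-1}(\lambda_i\lambda_j)^\alpha d_{ij}^{2-m}.
\end{equation}
Since $\alpha>2$, we have $\int\Sigma\le C\sum\lambda_i^\alpha=o(E)$. Treating small and large $d_{ij}$ separately, we get $\sum_{i\ne j}\int W_iW_j=o(E)$. So $\int\Sigma^2=O(E)$. By interpolation, $\int\Sigma^p$ and $\|\Sigma\|_{L^{2m/(m+2)}}^2$ are $o(E)$.

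Let $T_i:=\Sigma-W_i$ and $T:=\min_iT_i$. The functions $\varphi_i:=(W_i-T_i)^+$ are positive on disjoint sets, and $\Sigma-\sum\varphi_i=\min\{\Sigma,2T\}\ge T$. Since $W_i$ and $T_i$ are supersolutions of $\Delta_g+C_0$ and $\Sigma-\varphi_i\le2T_i$,
\[
\Big\|\Sigma-\sum_i\varphi_i\Big\|^2=\sum_i\langle W_i,\Sigma-\varphi_i\rangle-3\sum_i\langle T_i,\varphi_i\rangle\le2\sum_i\langle W_i,T_i\rangle\le CE.
\]
Hence $\int T^{p+1}=o(E)$ and $\int\Sigma^pT\le C(I+\int T^{p+1})\le CE$. By interpolation, $\int\Sigma T^p=o(E)$.

As $0\le\Sigma^p-\sum W_i^p\le p\Sigma^{p-1}T$, this difference has norm $O(E^{p/(p+1)})=o(\sqrt E)$ in $L^{2m/(m+2)}$. Therefore
\[
J_t'(u_t-\Sigma)=\Sigma^p-\sum_iW_i^p+O(\Sigma)
\]
has norm $o(\sqrt E)$. Moreover, we have the pointwise estimates
\begin{gather*}
\Sigma^{p+1}=\sum_iW_i^{p+1}+(p+1)\sum_iW_i^pT_i+O(\Sigma T^p),\\
\Phi(u_t-\Sigma)=\Phi(u_t)+\Phi(\Sigma)+O(\Sigma+\Sigma^p).
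\end{gather*}
They yield
\begin{equation}\label{ansatz}
J_t(u_t-\Sigma)=J_t(u_t)+\sum_iJ_t(W_i)-\tfrac12I+o(E).
\end{equation}
By Aubin's computation \cite{au}, $J_t(W_i)=\beta+C_2(h(x_i)+t)\lambda_i^2+o(\lambda_i^2)$.

\textsc{Step 2: the linearization.} Define $\cK$ by $\langle\cK\psi,\psi'\rangle=p\int\Sigma^{p-1}\psi\psi'$. In the Gram matrix of the functions $W_i,Z_{il}$, the absolute values of the entries involving two different bubbles add up to $O(E)$. So this matrix is diagonal and uniformly positive, up to $o(1)$. By the estimate for $\Sigma^p-\sum W_i^p$, we have $\cK=1+o(1)$ on $\cZ$ and $\cK=p+o(1)$ on the span of the $W_i$.

Let $\psi=\Sigma\zeta$ be orthogonal to both spaces. The identity
\[
\|w\zeta\|^2=\int\left(w^2|\nabla\zeta|^2+\zeta^2w(\Delta_g+C_0)w\right)
\]
shows that $\sum_i\|W_i\zeta\|^2\le\|\psi\|^2$ and $\sum_i\int W_i^p\Sigma\zeta^2\le\|\psi\|^2$. The spectral gap of one bubble \cite{be} gives, for some $\vartheta<1$,
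\[
p\int W_i^{p+1}\zeta^2\le\vartheta\|W_i\zeta\|^2+C\sum_{Z\in\{W_i,Z_{i0},\dots,Z_{im}\}}\Big(\int W_i^{p-1}Z\,W_i\zeta\Big)^2.
\]
Write $W_i\zeta=\psi-T_i\zeta$. By orthogonality and the Cauchy--Schwarz inequality, each square is at most $C(\int W_i|\psi|)^2+CI\int W_i^p\Sigma\zeta^2$. These terms add up to $o(\|\psi\|^2)$. Also,
\[
\int\Big(\Sigma^{p+1}-\sum_iW_i^{p+1}\Big)\zeta^2\le C\int T^{p-1}\psi^2=o(\|\psi\|^2).
\]
So $0\le\langle\cK\psi,\psi\rangle\le(\vartheta+o(1))\|\psi\|^2$.

Let $\Pi$ be the orthogonal projection onto $\cZ$. We have shown that $\cK$ is uniformly bounded and that $1-\cK+\Pi$ is uniformly invertible. Since $\Sigma\to0$ in $L^2$, the operators $\cK$ and $\Pi=\Pi\cK+o(1)$ tend strongly to $0$. Write $J''(u_0)=1-\cK_0$, with $\cK_0$ compact. The function $|u_t-\Sigma|^{p-1}-u_0^{p-1}-\Sigma^{p-1}$ is $o(1)$ in $L^{m/2}$. Hence
\[
(1-\Pi)J_t''(u_t-\Sigma)(1-\Pi)+\Pi=(1-\cK_0)(1-\cK+\Pi)+o(1),
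\]
and this operator is uniformly invertible.

\textsc{Step 3: conclusion.} As $p<2$, the map $J_t''$ is uniformly H\"older continuous. The contraction principle gives $\psi\in\cZ^\perp$ with $\|\psi\|^2=o(E)$ and $\nabla J_t(u_{t,z})\in\cZ$. The expansion of $F_t$ follows from \eqref{ansatz}. Differentiating the relations $\langle\psi,Z_{il}\rangle=0$, we see that $\nabla F_t$ is obtained from the coefficients of $\nabla J_t(u_{t,z})$ by a matrix which is minus the Gram matrix, up to $o(1)$. This gives the last assertion.

Finally, let $w:=\psi-\Sigma$. The equation satisfied by $\partial_tu_t$ yields
\[
\partial_tF_t=\frac12\int w^2-\int\left[\Phi'(u_t+w)-\Phi'(u_t)-\Phi''(u_t)w\right]\partial_tu_t.
\]
The last integral vanishes if $u_0=0$. If $u_0>0$, it is bounded by $C\int\min\{w^2,|w|^p\}\le C\int(\Sigma^p+\psi^2)=o(E)$. This proves \eqref{F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{add}]
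We decrease $\delta$ when necessary. Let $N$ be a large prime, and let $\mathbb Z_N$ permute the indices cyclically. Let $V:=\{s\in\mathbb R^N:\sum s_i=0\}$. Fix a coordinate ball on whose closure $h>0$, and let $\mathcal N$ be the space of $N$-tuples of distinct points in this ball.

The map $H^j(\mathbb Z_N;\mathbb F_N)\to H^j(\mathcal N/\mathbb Z_N;\mathbb F_N)$ is injective for $j\le(m-1)(N-1)$; see \cite[Section 6]{blz}. As $V$ is a sum of nontrivial complex characters, the Euler class of $V^{m-1}$ is a nonzero element of degree $(m-1)(N-1)$. So there is a compact invariant polyhedron $\mathcal X\subset\mathcal N$ such that this class is nonzero on $\mathcal X/\mathbb Z_N$.

For small $\epsilon>0$ define
\[
\gamma_0(x,s):=\left(x_i,\ \epsilon\,e^{s_i-\max_js_j}\right)_{i=1}^N,\qquad(x,s)\in\mathcal X\times V.
\]
Along $\gamma_0$ we have $\epsilon^2\le D\le N\epsilon^2$ and $I\le C_{\mathcal X}\epsilon^{m-2}$. So \eqref{F} gives $\inf F_t\circ\gamma_0>0$ for $0\le t\le N^{-1/2}$, if $\epsilon$ is small. Let $\mathcal H$ be the set of continuous equivariant maps $\gamma:\mathcal X\times V\to\{E<\delta\}$ at bounded distance from $\gamma_0$, and set
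\[
c(t):=\sup_{\gamma\in\mathcal H}\ \inf F_t\circ\gamma>0.
\]

We claim that $c(t)\le C/N$. Triangulate $M$, and let $\pi:M\to\mathbb R^{m-1}$ be affine on simplices and send the vertices to points in general position. Each fiber of $\pi$ meets each simplex in at most a segment. So any $N$ points in a fiber include two at distance at most $C/N$.

Given $\gamma=(x_i,\lambda_i)\in\mathcal H$, project $(\pi(x_i))_i$ and $(\log\lambda_i)_i$ along the diagonals. This gives an equivariant map
\[
(f_1,f_2):\mathcal X\times V\to V^{m-1}\oplus V,\qquad f_2(x,s)=s+O(1).
\]
For large $|s|$ it is linearly homotopic to $(0,s)$ without zeros. Its relative Euler class is therefore the product of the Euler class of $V^{m-1}$ with the Thom class of $V$, which is nonzero. So $(f_1,f_2)$ has a zero. At this zero all scales are equal to some $\lambda$, and two centers are within $C/N$ of each other. Since $I<\delta$, \eqref{pair} gives $\lambda\le C/N$. Hence $F_t\le CD\le C/N$ there, which proves the claim.

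By \eqref{F}, wherever $F_t\ge0$ we have $E\le CD$ and $\partial_tF_t\ge E/C$. So $c$ is nondecreasing, and there is $t\in(0,N^{-1/2})$ with $c'(t)\le CN^{-1/2}$. For $t'<t$ close to $t$, choose $\gamma\in\mathcal H$ with $\inf F_{t'}\circ\gamma\ge c(t')-(t-t')/N>0$. Then $\inf F_t\circ\gamma\to c(t)$ as $t'\to t$. At the points of $\gamma$ where $F_t\le c(t)+(t-t')/N$, we have
\[
E\le C\,\frac{F_t-F_{t'}}{t-t'}\le C_3N^{-1/2}.
\]
Note that $|\nabla E|\le CE$. The quantitative deformation lemma \cite[Lemma 2.3]{w}, applied to $-F_t$ with an equivariant pseudo-gradient field, now yields points $z_n$ such that
\[
F_t(z_n)\to c(t),\qquad\nabla F_t(z_n)\to0,\qquad E(z_n)\le2C_3N^{-1/2}.
\]
Indeed, otherwise a deformation with bounded displacement would push $\inf F_t\circ\gamma$ above $c(t)$.

By Lemma \ref{red}, $(u_{t,z_n})$ is a bounded Palais--Smale sequence for $J_t$. Since $c(t)>0$, the largest scale of $z_n$ is bounded away from $0$. So a subsequence converges weakly to a solution
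\[
u=u_t-\sum_{i\in\mathcal J}W_i+\psi,\qquad\mathcal J\ne\emptyset,
\]
for the potential $b+t$. As $N\to\infty$, we have $t\to0$, $\|\psi\|\to0$ and $u\to u_0$ in $L^2(M)$. The negative part of $u$ thus tends to $0$ in $L^2(M)$, but it stays bounded away from $0$ in $L^{2^*}(M)$. Hence $\min u\to-\infty$.
\end{proof}

\end{document}
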